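\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\numberwithin{equation}{section}

\begin{document}
\title{Existence of Steady Flows Past a Body at Arbitrary Reynolds Number
in Two-Dimensional Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steady flow past a body is one of the oldest boundary value problems for
viscous fluids. In the plane, a bound on the Dirichlet integral does not
control the state at infinity, and Leray's question of 1933 is whether a
prescribed state is attained when the Reynolds number is large. We answer
this question affirmatively for incompressible magnetohydrodynamics (MHD)
with aligned fields. For a smooth body of arbitrary shape, any positive
viscosity and resistivity, any nonzero applied magnetic field, and any stream
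speed other than the Alfv\'{e}n speed, we construct a steady solution with
finite Dirichlet integral that converges uniformly to the prescribed state.
No smallness or symmetry is assumed, and the magnetic field may be arbitrarily
weak. The main tool is the secondary symmetrization from the theory of
current-vortex sheets, which we use to make the flux across every section of
the stream definite. This bounds the energy on all the sections unless
arbitrarily large eddies form, and we show that Ohm's law excludes such eddies.
\end{abstract}
\maketitle

\section{Introduction}

We study the steady motion of a viscous, incompressible, conducting fluid past
a fixed body in the plane. Let the body $K$ be the closure of a bounded,
simply connected, smooth domain, and let $\Omega=\R^2\setminus K$. The
equations of magnetohydrodynamics (MHD) are
\begin{equation}\label{1.1}
\begin{cases}
-\nu\Delta u+u\cdot\nabla u-b\cdot\nabla b+\nabla q=0,\quad \dv u=0
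 &\mbox{in }\Omega,\\
\mu\curl b=u_1b_2-u_2b_1,\quad \dv b=0 &\mbox{in }\R^2,\\
u=0 &\mbox{on }K,
\end{cases}
\end{equation}
where $u$, $b$, and $q$ are the velocity, magnetic field, and total pressure,
and $\nu>0$ and $\mu>0$ are the viscosity and resistivity. The second line is
Ohm's law with no applied electric field. The body is nonmagnetic, so that the
field passes through it, and it carries no current. At infinity we require
\begin{equation}\label{1.2}
u(x)\to Ue_1,\quad b(x)\to Be_1\qquad\mbox{as }|x|\to\infty,
\end{equation}
for given constants $U$ and $B$, with $e_1=(1,0)$. By Ohm's law, the two limits
are necessarily parallel if $\nabla b\in L^2$. The stream is sub-Alfv\'{e}nic
when $|U|<|B|$ and super-Alfv\'{e}nic when $|U|>|B|$.

For the Navier-Stokes equations ($b\equiv0$), Leray \cite{Le} constructed
solutions with finite Dirichlet integral and left open whether they attain the
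prescribed velocity. Finn-Smith \cite{FS} solved the problem for small Reynolds
number. The behavior of large solutions was analyzed by Gilbarg-Weinberger
\cite{GW} and Amick \cite{Am2}. Korobkov-Pileckas-Russo \cite{KPR2,KPR3} proved
that every solution with finite Dirichlet integral has some uniform limit and
that Leray's solutions are nontrivial. Korobkov-Ren \cite{KR} identified their
limit with the prescribed one for small Reynolds number; see also
Guillod-Korobkov-Ren \cite{GKR} and the monograph \cite{Ga}. The results for
large solutions depend on the maximum principles for the vorticity and the
Bernoulli function.

For MHD, problem \eqref{1.1}--\eqref{1.2} is the classical aligned-field
problem. It was studied by linearization and formal asymptotics in Sears-Resler
\cite{SR}, Greenspan-Carrier \cite{GC}, and Hasimoto \cite{Ha}. That theory
predicts an upstream wake when $|U|<|B|$ and degenerates when $|U|=|B|$. For
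the nonlinear equations, the Lorentz force destroys the structure behind the two
maximum principles. Liouville theorems in the whole plane were obtained, under
additional conditions on $b$, by Wang-Wang \cite{WW} and De
Nitti-Hounkpe-Schulz \cite{DHS}. We know of no earlier existence theorem for
\eqref{1.1}--\eqref{1.2} with large data.

Our aim is to solve \eqref{1.1}--\eqref{1.2} for all $\nu,\mu>0$ whenever
$B\ne0$ and $|U|\ne|B|$. There are two main difficulties. The first is Leray's:
functions with bounded Dirichlet integral can drift from one constant to another
over many scales, so that approximate solutions may lose \eqref{1.2} in the
limit. The second is specific to MHD. Since $b$ does not vanish on the body, the
usual cutoff argument does not bound the Dirichlet integral, and that integral
does not by itself bound $b$ near the body.

We treat the first difficulty with an idea from the theory of compressible
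current-vortex sheets. Chen-Wang \cite{CW}, following Trakhinin \cite{Tr},
multiply the MHD system by a second symmetrizer, which adds a multiple of the
cross helicity to the energy. They choose the multiple so that the quadratic
form on the front is dissipative. Here the lines $\{x_1=\mathrm{const}\}$ take
the place of the front. The energy flux across them is indefinite when
$|U|<|B|$, but one combination with the cross helicity has a definite quadratic
flux whenever $|U|\ne|B|$. This bounds the energy on every such line, unless
the cubic terms compete with the quadratic ones. In the latter case, a
rescaling produces a nontrivial steady ideal flow of finite relative energy
without closed field lines, and we prove that no such flow exists. For the
second difficulty, we use the balance of cross helicity again, now in a thin
magnetic flux tube.

Several other known ideas enter the proof. The Dirichlet integral is bounded by
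Leray's contradiction argument, with the Bernoulli law for Sobolev solutions as
in \cite{Am1,KPR1}. Estimates across long annuli and rescalings to ideal flows
were used for the Navier-Stokes equations in \cite{KR,GKR}. The maximum
principle for the magnetic flux function was exploited in \cite{DHS}. The
constraints that small diffusion imposes on ideal limits go back to Batchelor
\cite{Ba} and Weiss \cite{We}.

In Section 2, we state the main theorem and derive the basic identities. In
Section 3, we construct approximate solutions. We bound their Dirichlet
integrals in Section 4 and their sectional energies in Section 5, and we pass to
the limit in Section 6. Two lemmas on magnetic field lines, used in Sections
4--5, are proved in Section 7.

\section{Aligned Flows Past a Body and Main Theorem}

In this section, we state our result and introduce the damped problem by which
it is proved. Set
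$$
v=u-Ue_1,\qquad \beta=b-Be_1,\qquad z=(v,\beta).
$$

\medskip
{\bf Theorem 2.1 (Main Theorem).} {\it Let $\nu,\mu>0$, $B\ne0$, and
$|U|\ne|B|$. Then \eqref{1.1} has a solution $(u,b,q)$, smooth in $\Omega$, with
$u,b\in C(\R^2)\cap H^1_{loc}(\R^2)$, such that
\begin{equation}\label{2.1}
\int_{\R^2}\big(|\nabla z|^2+|z|^6\big)\,dx
+\sup_{x_1\in\R}\int_\R|z(x_1,x_2)|^2\,dx_2<\infty,
\end{equation}
and the limits \eqref{1.2} are attained uniformly.}

\medskip
{\bf Remark 2.1.} The field $B$ may be arbitrarily weak. However, our bounds are
not uniform as $B\to0$ or $|U|\to|B|$. We make no claim about the Navier-Stokes
problem, the Alfv\'{e}nic case, or uniqueness.

\medskip
If $U=0$, then $z=0$ is a solution. Hence we assume that $\lambda:=U/B\ne0$. Let
$D_r=\{|x|<r\}$. After a scaling, we may assume $K\subset D_{1/2}$. We write
$\|\cdot\|$ for the norm of $L^2(\R^2)$. The constants $C,c>0$ depend only on
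$(K,\nu,\mu,U,B)$.

With $y^\perp=(-y_2,y_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$, introduce
the stream function, flux function, vorticity, current, and Bernoulli function by
$$
u=\nabla^\perp\Psi,\quad b=\nabla^\perp\psi,\quad \omega=\Delta\Psi,\quad
j=\Delta\psi,\quad \Pi=q+\tfrac12(|u|^2-|b|^2).
$$
Then
\begin{equation}\label{2.2}
u\cdot\nabla u-b\cdot\nabla b
=\tfrac12\nabla(|u|^2-|b|^2)-\omega\nabla\Psi+j\nabla\psi,
\qquad u\cdot\nabla\psi=-b\cdot\nabla\Psi=u_1b_2-u_2b_1.
\end{equation}

\medskip
{\bf Damped Problem}: {\it For $\varepsilon>0$, find divergence-free fields
$v,\beta\in H^1(\R^2)$ and a pressure $q$ such that $u=0$ on $K$ and}
\begin{equation}\label{2.3}
\begin{cases}
-\nu\Delta v+u\cdot\nabla v-b\cdot\nabla\beta+\varepsilon v+\nabla q=0
 &\mbox{in }\Omega,\\
\mu\Delta\psi=u\cdot\nabla\psi &\mbox{in }\R^2.
\end{cases}
\end{equation}

By the standard bootstrap for the Stokes and Laplace equations (cf. \cite{Ga}),
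every $H^1_{loc}$ solution, for $\varepsilon\ge0$, is smooth in $\Omega$, and
$u$ and $b$ are continuous in $\R^2$. Testing the second equation with
truncations of $\psi$ and using $\dv u=0$, we obtain the maximum principle
\begin{equation}\label{2.4}
\min_{\partial G}\psi\le\psi\le\max_{\partial G}\psi
\qquad\mbox{in every bounded open set }G\subset\R^2.
\end{equation}
Applying $\nabla^\perp$ to the same equation gives
\begin{equation}\label{2.5}
-\mu\Delta\beta+u\cdot\nabla\beta-b\cdot\nabla v=0\qquad\mbox{in }\R^2.
\end{equation}

At the state \eqref{1.2}, the coefficient of $\partial_1z$ in
$\eqref{2.3}_1$ and \eqref{2.5} is the matrix $\mathcal A$ below. We take
$\mathcal D$ as the secondary symmetrizer:
$$
\mathcal A=\begin{pmatrix}UI_2&-BI_2\\-BI_2&UI_2\end{pmatrix},\qquad
\mathcal D=\begin{pmatrix}UI_2&BI_2\\BI_2&UI_2\end{pmatrix},\qquad
\mathcal D\mathcal A=(U^2-B^2)I_4.
$$
Up to a factor, $\mathcal D$ has the form of the velocity-field block of the
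symmetrizer in \cite{CW,Tr} at unit density. We will not need $\mathcal D$ to be
positive. A direct calculation gives
\begin{equation}\label{2.6}
(u\cdot\nabla v-b\cdot\nabla\beta)\cdot(Uv+B\beta)
+(u\cdot\nabla\beta-b\cdot\nabla v)\cdot(Bv+U\beta)=\dv\mathcal F,
\end{equation}
where $\mathcal F=(\frac U2|z|^2+Bv\cdot\beta)u-(\frac B2|z|^2+Uv\cdot\beta)b$.
Its first component satisfies
\begin{equation}\label{2.7}
\big|\mathcal F_1-\tfrac12(U^2-B^2)|z|^2\big|\le C|z|^3.
\end{equation}

We also need the balance of cross helicity in a flux tube. By \eqref{2.2}, the
momentum equation reads
$\nabla\Pi=\omega\nabla\Psi-j\nabla\psi+\nu\nabla^\perp\omega-\varepsilon v$.
Multiplying by $\chi(\psi)b$ for a smooth function $\chi$ and using
$b\cdot\nabla\Psi=-\mu j$, we find
\begin{equation}\label{2.8}
\dv\big(\chi(\psi)(\Pi b-\nu\omega\nabla\psi)\big)
=-\chi(\psi)\big((\nu+\mu)\omega j+\varepsilon v\cdot b\big)
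-\nu\chi'(\psi)\omega|b|^2\qquad\mbox{in }\Omega.
\end{equation}

\section{Construction of the Approximate Solutions}

In this section, we solve the damped problem and represent its pressure. Fix
$a=\nabla^\perp\alpha$, where $\alpha\in C_c^\infty(D_1)$ equals $Ux_2$ near
$K$. Thus $a=-Ue_1$ near $K$. We let the damping coefficient depend on the
solution, which makes the problem coercive.

\medskip
{\bf Lemma 3.1.} {\it For each $\kappa\in(0,1]$, there exist
$\varepsilon\in(0,C]$ and a solution of the damped problem such that
$J:=(1+\|\nabla z\|^2+\varepsilon^2/\kappa)^{1/2}$ satisfies}
\begin{gather}
\varepsilon\|z\|^2\le CJ^2,\label{3.1}\\
J^2\le C+C\int\big(\nu\nabla v:\nabla a+\varepsilon v\cdot a
+(u\cdot\nabla u-b\cdot\nabla b)\cdot a\big)\,dx.\label{3.2}
\end{gather}

{\it Proof.} We proceed in three steps.

{\it Step 1. The magnetic field.} Choose linearly independent divergence-free
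fields $w_k\in C_c^\infty(\Omega)$ whose span is $H^1$-dense among all such
fields. Each $v\in\mathrm{span}(a,w_1,\dots,w_n)$ equals $\nabla^\perp\sigma$
for a unique $\sigma\in C_c^\infty(\R^2)$. Since this space has finite
dimension, there is $\delta=\delta_n\in(0,1/n)$ such that
$\delta\|\sigma\|^2\le\mu\|v\|^2$ on it.

For $v\in a+\mathrm{span}(w_1,\dots,w_n)$, the Lax-Milgram lemma gives a unique
solution $\varphi\in H^1(\R^2)$ of
\begin{equation}\label{3.3}
-\mu\Delta\varphi+\delta\varphi+u\cdot\nabla\psi=0,\qquad \psi=-Bx_2+\varphi.
\end{equation}
It belongs to every $H^m(\R^2)$ and depends continuously on $v$. Set
$\beta=\nabla^\perp\varphi$. The function $g=\sigma-\lambda\varphi$ is a stream
function of $u-\lambda b$, so that $u\cdot\nabla g=-\lambda u\cdot\nabla\psi$.
Since $\int g\,u\cdot\nabla g=0$, testing \eqref{3.3} with $g$ yields
$$
\lambda(\mu\|\beta\|^2+\delta\|\varphi\|^2)
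=\int(\mu\beta\cdot v+\delta\varphi\sigma)\,dx.
$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{3.4}
\lambda^2(\mu\|\beta\|^2+\delta\|\varphi\|^2)
\le\mu\|v\|^2+\delta\|\sigma\|^2\le2\mu\|v\|^2.
\end{equation}

{\it Step 2. The velocity.} Define
$$
N(v;w)=\int\big(\nu\nabla v:\nabla w+\kappa\|v\|^2v\cdot w
+(u\cdot\nabla v-b\cdot\nabla\beta)\cdot w\big)\,dx.
$$
Apply $\nabla^\perp$ to \eqref{3.3} and test with $\beta$. This gives
$-\int(b\cdot\nabla\beta)\cdot v=\mu\|\nabla\beta\|^2+\delta\|\beta\|^2$, and
hence
\begin{equation}\label{3.5}
N(v;v)\ge\nu\|\nabla v\|^2+\mu\|\nabla\beta\|^2+\kappa\|v\|^4.
\end{equation}
In $N(v;a)$, we move all the derivatives onto $a$. Using \eqref{3.4} and
$\|v\|^2\ge U^2|K|$, we obtain
$$
|N(v;a)|\le C(\|v\|^2+\kappa\|v\|^3).
$$
Thus $N(v;v-a)>0$ when $\|v\|$ is large. Brouwer's theorem provides $v_n$ with
$N(v_n;w_k)=0$ for $k\le n$, and in particular $N(v_n;v_n)=N(v_n;a)$. The number
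$\varepsilon_n=\kappa\|v_n\|^2$ then satisfies
$\varepsilon_n\le C(1+\sqrt{\kappa\varepsilon_n})$, so that
$c\kappa\le\varepsilon_n\le C$.

{\it Step 3. The limit $n\to\infty$.} For fixed $\kappa$, the sequence
$(v_n,\beta_n)$ is bounded in $H^1(\R^2)$, and $\delta_n\varphi_n\to0$ in $L^2$
by \eqref{3.4}. Along a subsequence, $\varepsilon_n\to\varepsilon>0$, and
$(v_n,\beta_n)\to z$ weakly in $H^1$ and strongly in $L^4_{loc}$. The limit
solves \eqref{2.3}, with $q$ given by de Rham's theorem. Since
$\|v_n\|^2\to\varepsilon/\kappa$, estimate \eqref{3.4} gives
$\|z\|^2\le C\varepsilon/\kappa$, which implies \eqref{3.1}. Finally,
\eqref{3.2} follows from \eqref{3.5}, the identity $N(v_n;v_n)=N(v_n;a)$, and
weak lower semicontinuity. \qed

\medskip
We call the solutions in Lemma 3.1 {\it approximate solutions}. For each of
them, let $A$ be the modulus of the mean of $b$ over $D_1$. Since $u=0$ on $K$,
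the Poincar\'{e} inequality gives
\begin{equation}\label{3.6}
\|u\|_{H^1(D_1)}\le CJ,\qquad \|b\|_{H^1(D_1)}\le C(J+A).
\end{equation}

\medskip
{\bf Lemma 3.2.} {\it The pressure can be extended to $\R^2$ and normalized so
that
\begin{equation}\label{3.7}
-\nu\Delta v+u\cdot\nabla v-b\cdot\nabla\beta+\varepsilon v+\nabla q=f
\quad\mbox{in }\R^2,\qquad \mathrm{supp}\,f\subset K,\qquad
\|f\|_{H^{-1}}\le CJ(J+A),
\end{equation}
and $q=q'+q''$. Here $q'=\sum_{i,k}R_iR_k(v_iv_k-\beta_i\beta_k)$, with $R_i$
the Riesz transforms, and}
\begin{equation}\label{3.8}
\|q'\|_{L^\infty}+\|\nabla q'\|\le CJ^2,\qquad
\|q''\|_{L^2(D_1)}+\sup_{|x|\ge1}\big(|x||q''|+|x|^2|\nabla q''|\big)
\le CJ(J+A).
\end{equation}

{\it Proof.} By \eqref{3.6}, the terms in the momentum equation other than
$\nabla q$ are bounded by $CJ(J+A)$ in $H^{-1}(D_1)$. Let $\bar q$ be the mean
of $q$ over the connected smooth domain $\Omega\cap D_1$. Ne\v{c}as' inequality
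gives $\|q-\bar q\|_{L^2(\Omega\cap D_1)}\le CJ(J+A)$. Extending $q$ by $\bar q$
in $K$, we obtain \eqref{3.7}.

Set $q''=\sum_i\frac{x_i}{2\pi|x|^2}*f_i$, which satisfies \eqref{3.8} because
$K\subset D_{1/2}$. Taking the divergence of \eqref{3.7} shows that $q-q'-q''$
is harmonic. Its gradient belongs to $H^{-1}(\R^2)$, so it is a constant, which
we take to be zero.

Finally, $\Delta q'=2\det\nabla v-2\det\nabla\beta$. Wente's inequality
\cite{Wn,CLMS} states that, for $w\in C_c^\infty(\R^2;\R^2)$, the decaying
solution of $\Delta p=\det\nabla w$ satisfies
$\|p\|_{L^\infty}+\|\nabla p\|\le C\|\nabla w\|^2$. Approximating $v$ and
$\beta$ in $H^1$ by divergence-free test fields, we obtain the bound for $q'$.
\qed

\section{Uniform Estimates I: The Dirichlet Integral}

We now bound $J$ independently of $\kappa$. We first state two lemmas. The first
one shows that the magnetic field cannot drift to a large value on the way from
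infinity to the body.

\medskip
{\bf Lemma 4.1.} {\it The approximate solutions satisfy $A\le CJ$.}

\medskip
The second one describes the inviscid flows that arise as limits. Let $K'$ be
either $K$, a single point, or the empty set, and let $O=\R^2\setminus K'$. We
call $(u,b)=(\nabla^\perp\Psi,\nabla^\perp\psi)\in H^1_{loc}(\R^2)$ an
{\it ideal limit in $O$} if $\nabla u,\nabla b\in L^2(\R^2)$ and the following
hold:
\begin{enumerate}
\item[(a)] $u\cdot\nabla\psi=0$ a.e., and
$\omega\nabla\Psi-j\nabla\psi=\nabla\Pi$ in $O$ for some
$\Pi\in W^{1,3/2}_{loc}(O)$;
\item[(b)] $\psi$ satisfies \eqref{2.4};
\item[(c)] in the case $K'=K$, we have $u=0$ and $j=0$ a.e. in $K$, and
$\int_G\chi(\psi)j\,dx=0$ for every bounded open set $G$ and every
$\chi\in C_c^\infty(\R)$ whose support is disjoint from
$\psi(\partial G\cap\overline\Omega)$.
\end{enumerate}

\medskip
{\bf Lemma 4.2.} {\it Let $(u,b)$ be an ideal limit in $O$.

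{\rm (i)} We have $\nabla\Pi=0$ a.e. in $O\cap\{b\ne0\}$. Consequently,
$|\nabla\Pi|\le|\omega||u|$ a.e. in $O$.

{\rm (ii)} If $K'$ has at most one point and $u-Ue_1,\,b-Be_1\in L^2(\R^2)$,
then $u\equiv Ue_1$ and $b\equiv Be_1$.}

\medskip
Both lemmas are proved in Section 7. They lead to the first uniform estimate.

\medskip
{\bf Theorem 4.1.} {\it The approximate solutions satisfy $J+A\le C$.}

\medskip
{\it Proof.} By Lemma 4.1, it suffices to bound $J$. Suppose that
$J_n\to\infty$ along a sequence of approximate solutions.

{\it Step 1.} Let $(u_n,b_n)$ be these solutions divided by $J_n$. Normalize
their potentials by $\psi_n(0)=0$ and $\Psi_n=0$ on the connected set $K$. By
\eqref{3.6} and Lemma 4.1, a subsequence converges to some $(u,b)$, weakly in
$H^1_{loc}$ and strongly in $L^4_{loc}$. Moreover, $\psi_n\to\psi$ locally
uniformly, and $\nabla u,\nabla b\in L^2$.

The normalized fields solve \eqref{2.3} with $(\nu,\mu,\varepsilon,U,B)$ divided
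by $J_n$. Hence (a) follows from \eqref{2.2} and de Rham's theorem, and (b)
follows from the locally uniform convergence. Ohm's law gives $j_n=0$ in $K$.
For $G$ and $\chi$ as in (c) and large $n$, the continuous function
$\chi(\psi_n)\Psi_n$ vanishes on $\partial G$, so that it belongs to $H^1_0(G)$.
Therefore
$$
\frac{\mu}{J_n}\int_G\chi(\psi_n)j_n\,dx
=-\int_Gb_n\cdot\nabla\big(\chi(\psi_n)\Psi_n\big)\,dx=0.
$$
This gives (c), and $(u,b)$ is an ideal limit in $\Omega$.

{\it Step 2.} Divide \eqref{3.2} by $J_n^2$. The linear terms are $O(1/J_n)$ by
\eqref{3.6}. Using \eqref{2.2}, (a), and (c), we obtain
\begin{equation}\label{4.1}
0<\int(u\cdot\nabla u-b\cdot\nabla b)\cdot a\,dx
=-\int_\Omega\nabla\Pi\cdot a\,dx.
\end{equation}
Let $d=\mathrm{dist}(\cdot,K)$ and $a_t=\nabla^\perp(Ux_2\vartheta(d/t))$, where
$\vartheta$ is smooth, equal to $1$ on $[0,1/2]$, and equal to $0$ on
$[1,\infty)$. For small $t>0$, the field $a-a_t$ is a divergence-free test field
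in $\Omega$, and $|a_t|\le C/d$. Thus Lemma 4.2(i) yields
$$
\Big|\int_\Omega\nabla\Pi\cdot a\,dx\Big|
=\Big|\int_\Omega\nabla\Pi\cdot a_t\,dx\Big|
\le C\int_{\{0<d<t\}}|\omega|\frac{|u|}{d}\,dx.
$$
By Hardy's inequality, $u/d\in L^2(\Omega\cap D_1)$. Hence the right-hand side
tends to zero as $t\to0$, which contradicts \eqref{4.1}. \qed

\section{Uniform Estimates II: Secondary Symmetrization and Sectional Energy}

In this section, we prove the estimate that preserves the state at infinity. For
an approximate solution and $R\ge1$, define
$$
M(R)=\sup_{s\in\R}\int_{\{s<x_1<s+R\}}|z|^2\,dx.
$$
Since $z\in L^2(\R^2)$, the function $M$ is continuous, nondecreasing, and
bounded.

\medskip
{\bf Theorem 5.1.} {\it The approximate solutions satisfy $M(1)\le C$.}

\medskip
{\it Proof.} Suppose that $M(1)\to\infty$ along a sequence. By the intermediate
value theorem, each solution far enough in the sequence has a scale $R>1$ with
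\begin{equation}\label{5.1}
M:=M(R)=R^{3/2},
\end{equation}
and $R\to\infty$ because $M\ge M(1)$. Choose a strip $S=\{s<x_1<s+R\}$ with
$\int_S|z|^2\ge M/2$. Set $S_k=S+kRe_1$ and $S^*=S_{-1}\cup S\cup S_1$. We
derive a contradiction in four steps.

{\it Step 1. The flux estimate.} Let $\theta(x_1)$ be the continuous function
that equals $0$ for $x_1\le s$, equals $1$ for $x_1\ge s+R$, and is affine in
between. Test \eqref{3.7} with $\theta(Uv+B\beta)$ and \eqref{2.5} with
$\theta(Bv+U\beta)$. The integrations by parts are justified by a cutoff at
infinity, since $z\in H^1$, $q'\in L^2$, and $q''=O(|x|^{-1})$. By \eqref{2.6},
$$
\frac1R\Big|\int_S\big(\mathcal F_1+q(Uv_1+B\beta_1)\big)\,dx\Big|
\le C\Big(\|\nabla z\|^2+\varepsilon\|z\|^2+\frac1R\int_S|z||\nabla z|\,dx
+\|f\|_{H^{-1}}\|z\|_{H^1(D_1)}\Big).
$$
The right-hand side is bounded, by Theorem 4.1, \eqref{3.1},
\eqref{3.6}--\eqref{3.7}, and $M^{1/2}\le R$. Since $U^2\ne B^2$, we deduce from
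\eqref{2.7} that
\begin{equation}\label{5.2}
M\le CR+CM^{1/2}\big(\|z\|_{L^4(S)}^2+\|q\|_{L^2(S)}\big).
\end{equation}

{\it Step 2. The pressure.} From \eqref{3.8}, we have
$\|q''\|_{L^2(S)}\le CR^{1/2}$. In the formula for $q'$, we split
$v_iv_k-\beta_i\beta_k$ according to the strips. The part supported in $S^*$
contributes at most $C\|z\|_{L^4(S^*)}^2$ to $\|q'\|_{L^2(S)}$. Off the
diagonal, the kernels are bounded by $C|x-y|^{-2}$. Hence, for $|k|\ge2$, the
part supported in $S_k$ contributes at most
$$
CM\sup_{y\in S_k}\Big(\int_S|x-y|^{-4}\,dx\Big)^{1/2}
\le CMR^{-1}|k|^{-3/2}=CR^{1/2}|k|^{-3/2}.
$$
Thus \eqref{5.2} becomes $M\le CR^{5/4}+CM^{1/2}\|z\|_{L^4(S^*)}^2$. For large
$R$, it follows from \eqref{5.1} that
\begin{equation}\label{5.3}
\int_{S^*}|z|^4\,dx\ge cM.
\end{equation}

{\it Step 3. Concentration} (cf. \cite{Li}). Set $r=M^{1/2}=R^{3/4}$, and cover
$S^*$ by the squares $Q$ of a grid of side $r$ that meet it. Their union lies in
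five strips of width $R$. On each square,
$$
\int_Q|z|^4\,dx\le C\int_Q|z|^2\,dx\int_Q\big(|\nabla z|^2+r^{-2}|z|^2\big)\,dx.
$$
The sum of the last factors is at most $J^2+5$. By \eqref{5.3}, some square,
with center $x_Q$, satisfies $\int_Q|z|^2\ge cr^2$.

{\it Step 4. Rescaling.} The functions $\tilde z(x)=z(x_Q+rx)$ satisfy
$$
\|\nabla\tilde z\|\le C,\qquad
\int_{\{|x_1|<R/(2r)\}}|\tilde z|^2\,dx\le1,\qquad
\int_{D_1}|\tilde z|^2\,dx\ge c.
$$
Since $R/r\to\infty$, a subsequence converges, weakly in $H^1_{loc}$ and strongly
in $L^4_{loc}$, to a nonzero element of $H^1(\R^2)$. The rescaled bodies have
diameter at most $1/r$. We may assume that they converge to a point or escape to
infinity, and we define $K'$ to be that point or the empty set, respectively.

The rescaled fields solve \eqref{2.3} with coefficients
$(\nu/r,\mu/r,\varepsilon r)$. All three tend to zero, because
$\varepsilon r^2\le\varepsilon\|z\|^2\le C$. The rescaled flux functions,
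normalized to vanish at the origin, converge locally uniformly. Hence the limit
satisfies (a) and (b) in $O=\R^2\setminus K'$. It is therefore a nonconstant
ideal limit of finite relative energy, which contradicts Lemma 4.2(ii). \qed

\section{Convergence of the Approximate Solutions\\
and Existence of the Steady Flow}

We now prove Theorem 2.1. Let $\kappa\to0$. Theorem 4.1 gives
$\varepsilon^2\le C\kappa$, so that $\varepsilon\to0$. By Theorems 4.1 and 5.1,
a subsequence of the approximate solutions converges weakly in
$H^1_{loc}(\R^2)$ and strongly in $L^4_{loc}(\R^2)$. The limit solves
\eqref{1.1}, has the regularity noted after \eqref{2.3}, and satisfies
\begin{equation}\label{6.1}
\|\nabla z\|^2+\sup_{s\in\R}\int_{\{s<x_1<s+1\}}|z|^2\,dx\le C.
\end{equation}

The trace inequality on unit strips yields
$\sup_{x_1}\|z(x_1,\cdot)\|_{L^2(\R)}\le C$. For a.e. $x_1$, we also have
$$
\int_\R|z|^6\,dx_2
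\le C\|z(x_1,\cdot)\|_{L^2(\R)}^4\|\partial_2z(x_1,\cdot)\|_{L^2(\R)}^2.
$$
Integration in $x_1$ gives $z\in L^6(\R^2)$, which proves \eqref{2.1}.

It follows that $\|z\|_{H^1(x+D_2)}\to0$ as $|x|\to\infty$. Then
$u\cdot\nabla v-b\cdot\nabla\beta$ and $u\cdot\nabla\beta-b\cdot\nabla v$ tend
to zero in $L^{3/2}(x+D_2)$. The interior estimates for the Stokes system and
for \eqref{2.5} imply
$$
|z(x)|\le C\|z\|_{W^{2,3/2}(x+D_1)}\to0\qquad\mbox{as }|x|\to\infty.
$$
This is \eqref{1.2}. To complete the proof of Theorem 2.1, it remains to
establish Lemmas 4.1--4.2.

\section{Estimates along the Field Lines: Proofs of Lemmas 4.1--4.2}

Both proofs follow the Bernoulli function along the magnetic field. They use
only the results of Sections 2--3.

\medskip
{\sc Proof of Lemma 4.1.} We may assume $A>0$. We show that $\eta:=J/A$ cannot
be smaller than a fixed positive constant. Suppose that $\eta$ is small. Since
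$J\ge1$, we then have $A\ge\max(1,4|B|)$.

{\it Step 1. Normalization and good circles.} In this proof, we divide
$u,b,v,\beta,\psi$ by $A$ and $q,\Pi$ by $A^2$, keep the same letters, and take
$\psi(0)=0$. Then \eqref{2.8} holds with $(\nu,\mu,\varepsilon)$ divided by $A$.
By \eqref{3.1} and \eqref{3.8},
\begin{equation}\label{7.1}
\|\nabla z\|+\varepsilon^{1/2}\|z\|+\|\nabla q\|_{L^2(|x|>1)}
+\|q\|_{L^\infty(|x|>1)}\le C\eta.
\end{equation}
For $k\ge0$, let $\bar u_k$ and $\bar b_k$ be the means of $u$ and $b$ over
$D_{2^k}$. Then
\begin{equation}\label{7.2}
|\bar b_0|=1,\qquad|\bar u_0|\le C\eta,\qquad
|\bar u_{k+1}-\bar u_k|+|\bar b_{k+1}-\bar b_k|\le C\eta.
\end{equation}
Recall that $\nabla\psi=-b^\perp$. The Sobolev-Poincar\'{e} and Morrey
inequalities give
\begin{equation}\label{7.3}
\|b\|_{L^4(D_{2^{k+2}})}^2\le C(1+k)^22^k,\qquad
|\psi(x)+\bar b_k^\perp\cdot x|\le C\eta2^k\quad\mbox{in }D_{2^{k+2}}.
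\end{equation}
By Fubini's theorem and the Poincar\'{e} inequality, we can choose
$\rho_k\in(2^k,2^{k+1})$ such that
\begin{equation}\label{7.4}
\int_{|x|=\rho_k}\big(|\nabla z|^2+|\nabla q|^2\big)\,dl\le C\eta^22^{-k},
\qquad\sup_{|x|=\rho_k}\big(|u-\bar u_k|+|b-\bar b_k|\big)\le C\eta,
\end{equation}
where $dl$ denotes arclength. We claim that
\begin{equation}\label{7.5}
|\bar b_k|\ge3/4\qquad\mbox{for all }k\ge0.
\end{equation}
Since $\beta\in L^2$ implies $|\bar b_k|\to|B|/A\le1/4$, this claim gives the
desired contradiction.

{\it Step 2. The flux tube.} Let $n=x/|x|$, $\ell_k=2^{3k/4}/16$, and
$$
\Gamma_k=\{x:\ |x|=\rho_k,\ |\psi|<\ell_k,\ b\cdot n>0\}.
$$
Assume that $|\bar b_k|\ge3/4$ for some $k$. Since $\ell_{k+1}\le2^k/8$,
estimate \eqref{7.3} shows that every point with $\rho_k\le|x|\le\rho_{k+1}$ and
$|\psi|\le\ell_{k+1}$ makes an angle less than $\pi/6$ with $\bar b_k$ or with
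$-\bar b_k$. Let $\Sigma_k$ be the annular sector of half-angle $\pi/6$ around
$\bar b_k$. On its two straight sides, $|\psi|>\ell_{k+1}$, and $\psi$ has
opposite signs there. By \eqref{7.2} and \eqref{7.4}, we have $b\cdot n\ge1/2$
on its two circular sides, while $b\cdot n<0$ on those of the opposite sector.

Along a circle, $|d\psi/dl|=|b\cdot n|$. Hence, for $i=k,k+1$, the set
$\Gamma_i$ is an arc of $\partial\Sigma_k$ of length at most $4\ell_i$, along
which $\psi$ runs monotonically through $(-\ell_i,\ell_i)$. Fix
$0\le\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$, and set
$\chi_k(s)=\ell_k^{-1}\chi(s/\ell_k)$. Then
$$
P_i=\int_{\Gamma_i}\chi_i(\psi)\,\Pi\,b\cdot n\,dl\quad(i=k,k+1),\qquad
\tilde P_{k+1}=\int_{\Gamma_{k+1}}\chi_k(\psi)\,\Pi\,b\cdot n\,dl
$$
are averages of $\Pi$ with respect to probability measures on these arcs. By
\eqref{7.2} and \eqref{7.4},
\begin{equation}\label{7.6}
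|P_{k+1}-\tilde P_{k+1}|\le\operatorname*{osc}_{\Gamma_{k+1}}\Pi
\le C(1+k)\ell_k^{1/2}\eta2^{-k/2}\le C\eta(1+k)2^{-k/8}.
\end{equation}

{\it Step 3. The balance of cross helicity.} We integrate \eqref{2.8}, with
$\chi_k$, over $\Sigma_k$. The straight sides contribute nothing. By
\eqref{7.4}, the viscous fluxes through the two arcs are at most
$C\eta(1+k)\ell_k^{-1/2}2^{-k/2}$. The mean of $\beta$ over $D_{2^k}$ has modulus
at least $1/2$, so that $2^k\le C\|\beta\|$ and
$\|b\|_{L^2(\Sigma_k)}\le C\|\beta\|$. Thus \eqref{7.1} and \eqref{7.3} give
$$
\int_{\Sigma_k}\big(|\omega j|+\varepsilon|v||b|\big)\,dx\le C\eta^2,\qquad
\int_{\Sigma_k}|\omega||b|^2\,dx\le C\eta(1+k)^22^k.
$$
Since $|\chi_k|\le C\ell_k^{-1}$ and $|\chi_k'|\le C\ell_k^{-2}$, we obtain
\begin{equation}\label{7.7}
|\tilde P_{k+1}-P_k|\le C\eta(1+k)^22^{-k/2}.
\end{equation}

{\it Step 4. Induction.} Claim \eqref{7.5} holds for $k=0$. Assume that it holds
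up to the index $k$. By \eqref{7.1}, \eqref{7.2}, and \eqref{7.4}, we have
$P_0\le-1/2+C\eta$. Summing \eqref{7.6}--\eqref{7.7} yields
$P_{k+1}\le-1/2+C\eta$, with $C$ independent of $k$. Hence, at some point of
$\Gamma_{k+1}$,
$$
|b|^2=|u|^2+2q-2\Pi\ge1-C\eta.
$$
Then \eqref{7.4} gives $|\bar b_{k+1}|\ge1-C\eta\ge3/4$. This proves
\eqref{7.5}. \qed

\bigskip
For Lemma 4.2, we use the following theorem of Bourgain-Korobkov-Kristensen
\cite{BKK} (see also \cite{KPR1}). {\it Let $G\subset\R^2$ be a bounded smooth
domain, and let $\psi\in W^{2,1}(G)$ be represented by a continuous function.
After a null set is removed from $\{\nabla\psi=0\}$, the image of this set under
$\psi$ has measure zero. For a.e. $s$, the set $\{\psi=s\}$ is a finite disjoint
union of $C^1$ curves, each of which is either a closed curve in $G$ or a simple
arc with endpoints on $\partial G$, transversal to $\partial G$.}

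We also use the coarea formula \cite{MSZ}:
$\int g|\nabla\psi|\,dx=\int_\R\int_{\{\psi=s\}}g\,dl\,ds$ for measurable
$g\ge0$. In particular, a property holds a.e. in $\{b\ne0\}$ if and only if it
holds $dl$-a.e. on almost every level set of $\psi$.

\medskip
{\sc Proof of Lemma 4.2.} There are five steps. Throughout, $s$ is taken outside
a suitable null set.

{\it Step 1. The field lines.} Apply the above theorem in the discs $D_m$,
$m\in\mathbb N$. We find that $\{\psi=s\}$ is a closed, embedded,
one-dimensional $C^1$ submanifold of $\R^2$. We call its components field lines.
If one of them were a closed curve, then (b) would give $\psi\equiv s$ inside
it, which is impossible. Thus every field line is unbounded.

If $K'$ has at most one point, we may assume that $\{\psi=s\}\subset O$. If
$K'=K$, we apply the theorem also in $\Omega\cap D_m$. Then each component of
$\{\psi=s\}\cap\Omega$ is either unbounded or an arc with both endpoints on
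$\partial K$, where its field line crosses $\partial K$ transversally.

{\it Step 2. Invariants.} Let $O'$ be open, and let $F\in W^{1,3/2}_{loc}(O')$
satisfy $b\cdot\nabla F=0$. We claim that, on each component of
$\{\psi=s\}\cap O'$, the vector $\nabla F$ is a constant multiple of
$\nabla\psi$.

Indeed, $X=\nabla^\perp F$ is divergence-free and $X\cdot\nabla\psi=0$. Since
$\psi\in W^{1,3}_{loc}$, we have
$$
\int\chi(\psi)X\cdot\nabla\zeta\,dx=0
\qquad\mbox{for all }\zeta\in C_c^1(O'),\ \chi\in C_c^\infty(\R).
$$
Thus the image under $\psi$ of the measure $X\cdot\nabla\zeta\,dx$ vanishes. The
part that comes from $\{b=0\}$ is singular by the above theorem. The remaining
part is absolutely continuous by the coarea formula. Hence both parts vanish.
Using a countable dense family of test functions, we obtain, for a.e. $s$,
$$
\int_{\{\psi=s\}}\frac{X}{|b|}\cdot\nabla\zeta\,dl=0
\qquad\mbox{for all }\zeta\in C_c^1(O').
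$$
Choose local $C^1$ coordinates in which the level set is $\{y_2=0\}$. Test
functions equal to $y_2\zeta_0(y_1)$ near the curve show that $X/|b|$ is tangent
to it. Those equal to $\zeta_0(y_1)$ then show that the tangential component is
constant. The same applies to $b/|b|$, by taking $F=\psi$. This proves the claim.

We apply the claim to $\Psi$ in $\R^2$ and to $\Pi$ in $O$, which is allowed by
(a) and \eqref{2.2}. On each field line $\gamma$, there is a constant
$\lambda_\gamma$ with $u=\lambda_\gamma b$. On each component $\gamma'$ of
$\gamma\cap O$, there is a constant $c_{\gamma'}$ with
\begin{equation}\label{7.8}
\nabla\Pi=c_{\gamma'}\nabla\psi,\qquad\lambda_\gamma\omega-j=c_{\gamma'}.
\end{equation}

{\it Step 3. Unbounded components.} Since $\nabla b\in L^2$, the mean of $|b|^4$
over $D_R$ grows at most like a power of $\log R$. Hence
$|b|^4(1+|x|)^{-3}\in L^1(\R^2)$. By the coarea formula,
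\begin{equation}\label{7.9}
\int_{\{\psi=s\}}\Big(\frac{\omega^2+j^2}{|b|}
+\frac{|b|^3}{(1+|x|)^3}\Big)\,dl<\infty.
\end{equation}
If $\gamma'$ is unbounded, then
$$
\infty=\int_{\gamma'}\frac{dl}{(1+|x|)^{3/4}}
\le\Big(\int_{\gamma'}\frac{|b|^3\,dl}{(1+|x|)^3}\Big)^{1/4}
\Big(\int_{\gamma'}\frac{dl}{|b|}\Big)^{3/4},
$$
so that $\int_{\gamma'}|b|^{-1}dl=\infty$. On the other hand,
\eqref{7.8}--\eqref{7.9} give
$\int_{\gamma'}c_{\gamma'}^2|b|^{-1}dl<\infty$. Therefore $c_{\gamma'}=0$.

{\it Step 4. Bounded components.} These occur only when $K'=K$. Consider the
countably many pairs $(G,I)$ in which $G$ is a finite union of discs with
rational centers and radii, $I$ is an open interval with rational endpoints, and
$I\cap\psi(\partial G\cap\overline\Omega)=\emptyset$. Since $b\in H^1_{loc}$, we
have $j=0$ a.e. on $\{b=0\}$. Thus (c) and the coarea formula show that, for $s$
outside one null set,
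\begin{equation}\label{7.10}
\int_{\{\psi=s\}\cap G\cap\Omega}\frac{j}{|b|}\,dl=0
\qquad\mbox{for every such pair with }s\in I.
\end{equation}

Let $\gamma'$ be a bounded component. Its field line enters the interior of $K$,
where $u=0$. Hence $\lambda_\gamma=0$, and $j=-c_{\gamma'}$ on $\gamma'$. The
closure of $\gamma'$ has positive distance from the rest of
$\{\psi=s\}\cap\overline\Omega$. We can therefore choose $G$ containing
$\overline{\gamma'}$ such that $\overline G$ misses that rest. The compact set
$\psi(\partial G\cap\overline\Omega)$ does not contain $s$, so that a suitable
interval $I$ exists. Now \eqref{7.10} gives $c_{\gamma'}=0$.

Steps 3--4 show that $\nabla\Pi=0$ a.e. in $O\cap\{b\ne0\}$. On $\{b=0\}$, we
have $\nabla\Pi=\omega\nabla\Psi$ by (a). This proves (i).

{\it Step 5. Proof of {\rm (ii)}.} The set $\{|b|<|B|/2\}$ has finite measure.
By the coarea formula, it meets almost every level set in a set of finite
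length. Since each field line $\gamma$ is unbounded, it follows that
$\int_\gamma|b|\,dl=\infty$. On the other hand,
$u-\lambda b=v-\lambda\beta\in L^2(\R^2)$, so that
$$
\int_\gamma(\lambda_\gamma-\lambda)^2|b|\,dl
=\int_\gamma\frac{|u-\lambda b|^2}{|b|}\,dl<\infty.
$$
Hence $\lambda_\gamma=\lambda$, that is, $u=\lambda b$ a.e. in $\{b\ne0\}$.

The gradient of an $H^1_{loc}$ function vanishes a.e. on its zero set. Thus
$\omega=\lambda j$ a.e. in $\{b\ne0\}$, and (i) and \eqref{7.8} give
$(\lambda^2-1)j=0$ there. Since $\lambda^2\ne1$ and $j=0$ a.e. in $\{b=0\}$, we
conclude that $j=0$ in $\R^2$. Then $\beta\in L^2(\R^2)$ has zero divergence and
curl, so that $\beta=0$. Consequently, $b=Be_1$ never vanishes, and
$u=\lambda b=Ue_1$. \qed

\begin{thebibliography}{99}

\bibitem{Am1} C. J. Amick, Existence of solutions to the nonhomogeneous steady
Navier-Stokes equations, {\it Indiana Univ. Math. J.} {\bf 33} (1984), 817--830.

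\bibitem{Am2} C. J. Amick, On Leray's problem of steady Navier-Stokes flow past
a body in the plane, {\it Acta Math.} {\bf 161} (1988), 71--130.

\bibitem{Ba} G. K. Batchelor, On steady laminar flow with closed streamlines at
large Reynolds number, {\it J. Fluid Mech.} {\bf 1} (1956), 177--190.

\bibitem{BKK} J. Bourgain, M. V. Korobkov, and J. Kristensen, On the Morse-Sard
property and level sets of Sobolev and BV functions, {\it Rev. Mat. Iberoam.}
{\bf 29} (2013), 1--23.

\bibitem{CW} G.-Q. Chen and Y.-G. Wang, Existence and stability of compressible
current-vortex sheets in three-dimensional magnetohydrodynamics, {\it Arch.
Ration. Mech. Anal.} {\bf 187} (2008), 369--408.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, and S. Semmes, Compensated
compactness and Hardy spaces, {\it J. Math. Pures Appl.} {\bf 72} (1993),
247--286.

\bibitem{DHS} N. De Nitti, F. Hounkpe, and S. Schulz, On Liouville-type theorems
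for the 2D stationary MHD equations, {\it Nonlinearity} {\bf 35} (2022),
870--888.

\bibitem{FS} R. Finn and D. R. Smith, On the stationary solutions of the
Navier-Stokes equations in two dimensions, {\it Arch. Ration. Mech. Anal.}
{\bf 25} (1967), 26--39.

\bibitem{Ga} G. P. Galdi, {\it An Introduction to the Mathematical Theory of the
Navier-Stokes Equations: Steady-State Problems}, 2nd ed., Springer, New York,
2011.

\bibitem{GW} D. Gilbarg and H. F. Weinberger, Asymptotic properties of steady
plane solutions of the Navier-Stokes equations with bounded Dirichlet integral,
{\it Ann. Scuola Norm. Sup. Pisa} {\bf 5} (1978), 381--404.

\bibitem{GC} H. P. Greenspan and G. F. Carrier, The magnetohydrodynamic flow
past a flat plate, {\it J. Fluid Mech.} {\bf 6} (1959), 77--96.

\bibitem{GKR} J. Guillod, M. Korobkov, and X. Ren, Existence and uniqueness for
plane stationary Navier-Stokes flows with compactly supported force, {\it Comm.
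Math. Phys.} {\bf 397} (2023), 729--762.

\bibitem{Ha} H. Hasimoto, Magnetohydrodynamic wakes in a viscous conducting
fluid, {\it Rev. Modern Phys.} {\bf 32} (1960), 860--866.

\bibitem{KPR1} M. V. Korobkov, K. Pileckas, and R. Russo, Solution of Leray's
problem for stationary Navier-Stokes equations in plane and axially symmetric
spatial domains, {\it Ann. of Math.} {\bf 181} (2015), 769--807.

\bibitem{KPR2} M. V. Korobkov, K. Pileckas, and R. Russo, On convergence of
arbitrary $D$-solution of steady Navier-Stokes system in 2D exterior domains,
{\it Arch. Ration. Mech. Anal.} {\bf 233} (2019), 385--407.

\bibitem{KPR3} M. V. Korobkov, K. Pileckas, and R. Russo, Leray's plane steady
state solutions are nontrivial, {\it Adv. Math.} {\bf 376} (2021), 107451.

\bibitem{KR} M. Korobkov and X. Ren, Leray's plane stationary solutions at small
Reynolds numbers, {\it J. Math. Pures Appl.} {\bf 158} (2022), 71--89.

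\bibitem{Le} J. Leray, \'{E}tude de diverses \'{e}quations int\'{e}grales non
lin\'{e}aires et de quelques probl\`{e}mes que pose l'hydrodynamique, {\it J.
Math. Pures Appl.} {\bf 12} (1933), 1--82.

\bibitem{Li} P.-L. Lions, The concentration-compactness principle in the
calculus of variations. The locally compact case, part 2, {\it Ann. Inst. H.
Poincar\'{e} Anal. Non Lin\'{e}aire} {\bf 1} (1984), 223--283.

\bibitem{MSZ} J. Mal\'{y}, D. Swanson, and W. P. Ziemer, The co-area formula for
Sobolev mappings, {\it Trans. Amer. Math. Soc.} {\bf 355} (2003), 477--492.

\bibitem{SR} W. R. Sears and E. L. Resler, Theory of thin airfoils in fluids of
high electrical conductivity, {\it J. Fluid Mech.} {\bf 5} (1959), 257--273.

\bibitem{Tr} Y. Trakhinin, Existence of compressible current-vortex sheets:
variable coefficients linear analysis, {\it Arch. Ration. Mech. Anal.}
{\bf 177} (2005), 331--366.

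\bibitem{WW} W. Wang and Y. Wang, Liouville-type theorems for the stationary MHD
equations in 2D, {\it Nonlinearity} {\bf 32} (2019), 4483--4505.

\bibitem{We} N. O. Weiss, The expulsion of magnetic flux by eddies, {\it Proc.
Roy. Soc. London Ser. A} {\bf 293} (1966), 310--328.

\bibitem{Wn} H. C. Wente, An existence theorem for surfaces of constant mean
curvature, {\it J. Math. Anal. Appl.} {\bf 26} (1969), 318--344.

\end{thebibliography}

\end{document}
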